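\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\QQ}{{\mathcal Q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title{Integrable modules for quantum toroidal algebras of type $ADE$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible integrable modules with finite dimensional weight spaces for the quantum toroidal algebras of simply laced type. At non-zero level they are highest or lowest weight modules. At level zero the non-trivial ones form three one-parameter families in type $A$ and four in types $D$ and $E$. The families correspond to the types of orbits of the McKay group on the projective line.
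\end{abstract}

\section*{Introduction}

Quantum toroidal algebras, introduced by Ginzburg, Kapranov and Vasserot \cite{GKV}, are the quantum affinizations of affine Kac-Moody algebras. For the related Lie algebras there is a long series of classifications of irreducible integrable modules with finite dimensional weight spaces. It includes affine algebras \cite{C, CP1}, toroidal algebras \cite{E}, Lie tori with non-trivial action of the center \cite{ES} and, recently, rational quantum tori \cite{RB}. Chari and Greenstein \cite{CG} treated quantum affine algebras.

For quantum toroidal algebras, the integrable highest weight modules were classified by Miki \cite{Mi}, Nakajima \cite{N1} and Hernandez \cite{H1}. There are other integrable modules. Hernandez \cite{H2} found one of level zero in type $A_3^{(1)}$. Further examples in type $A$ are the vector representations of \cite{FJMM} and the extremal loop weight modules of Mansuy \cite{Ma}. To our knowledge, a complete list has not been known in any type.

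We give the complete list in types $A_n^{(1)}$ $(n\geq2)$, $D_n^{(1)}$ and $E_n^{(1)}$ (Theorem \ref{main}). We use the algebra of \cite{N1, H1}, in which $q$ is not a root of unity and the central element in the loop direction equals $1$. Modules of non-zero level are highest or lowest weight modules, as one expects. At level zero the answer is very different from the classical one, where every dominant weight of the finite root system occurs. Let $\Gamma\subset SL_2(\CC)$ be the finite group attached to the Dynkin diagram. Each special $\Gamma$-orbit on $\PP^1$ gives one family of modules, depending on a spectral parameter. The remaining orbits together give one more family, and there are no other non-trivial modules.

Our first step resembles the method of Eswara Rao and Sharma \cite[Theorem 3.2 and Lemma 5.2]{ES}. The loop translates of a root vector are linearly dependent on a finite dimensional weight space. So a co-finite ideal acts as zero, and the action splits over finitely many points. In the quantum case the ideal depends on the weight space, and no ideal works for the whole module. The splitting still lets us discard some points and rescale the operators at the others. In this way a level zero module becomes a union of truncated highest weight modules, which we compute with an Euler class on a quiver variety.

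Several tools have predecessors. Operators attached to points occur in \cite{Y, GTL}. Our rescaling is a local form of the shift homomorphisms of \cite{FT}, and Proposition \ref{euler} is close in spirit to the use of generic quiver representations in \cite{N2, HL}. The counting arguments of section \ref{s3} follow \cite{C} and \cite[section 6]{ES}.

Section \ref{s1} fixes notation, and section \ref{s2} constructs the operators attached to points. Section \ref{s3} deals with non-zero level. In section \ref{s4} we show that a level zero module has $\ell$-weights of a very special shape. Section \ref{s5} describes the truncated modules, and in section \ref{s6} we assemble them and finish the classification.

\section{Notation and Preliminaries}\label{s1}

The ground field is $\CC$, and $\NN$ is the set of non-negative integers. We fix $q\in\CC^*$ which is not a root of unity.

\subsection{Quantum toroidal algebras}
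Let $I$ be the vertex set of a Dynkin diagram of type $A_n^{(1)}$ $(n\geq 2)$, $D_n^{(1)}$ or $E_n^{(1)}$, with extending vertex $0$ and Cartan matrix $(c_{ij})$. Write $i\sim j$ for adjacent vertices. Let $\alpha_i$ be the simple roots, $\delta=\sum n_i\alpha_i$ the null root and $P=\bigoplus\ZZ\Lambda_i\oplus\ZZ\delta$ the weight lattice. The weight $\mu=\sum\mu_i\Lambda_i+s\delta$ has \emph{classical part} $(\mu_i)_{i\in I}$, \emph{degree} $s$ and \emph{level} $\sum n_i\mu_i$.

The algebra $\UU$ is generated by $x^\pm_{i,r}$ $(r\in\ZZ)$, $h_{i,r}$ $(r\neq0)$ and a copy $\{k_y\}$ of the group $\Hom(P,\ZZ)$. The $h_{i,r}$ and $k_y$ all commute, and $k_yx^\pm_{i,r}k_y^{-1}=q^{\pm y(\alpha_i)}x^\pm_{i,r}$. Put $k_i=k_{\alpha_i^\vee}$ and
$$
x_i^\pm(z)=\sum_r x^\pm_{i,r}z^{-r},\qquad
\psi_i^\pm(z)=k_i^{\pm1}\exp\Big(\pm(q-q^{-1})\sum_{r>0}h_{i,\pm r}z^{\mp r}\Big).
$$
The other relations are
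\begin{align*}
(z-q^{\pm c_{ij}}w)\psi_i^\epsilon(z)x_j^\pm(w)&=(q^{\pm c_{ij}}z-w)x_j^\pm(w)\psi_i^\epsilon(z),\\
[x_i^+(z),x_j^-(w)]&=\delta_{ij}\,\frac{\psi_i^+(z)-\psi_i^-(z)}{q-q^{-1}}\sum_{r\in\ZZ}(z/w)^r,\\
(z-q^{\pm c_{ij}}w)x_i^\pm(z)x_j^\pm(w)&=(q^{\pm c_{ij}}z-w)x_j^\pm(w)x_i^\pm(z),
\end{align*}
together with the usual quantum Serre relations for the currents $x_i^\pm(z)$. There is an automorphism $\omega$ with $x^\pm_{i,r}\mapsto x^\mp_{i,-r}$, $h_{i,r}\mapsto-h_{i,-r}$ and $k_y\mapsto k_y^{-1}$.

\begin{defn}
A $\UU$-module $V$ is a weight module if $V=\bigoplus_{\mu\in P}V_\mu$, where $k_y$ acts on $V_\mu$ by $q^{y(\mu)}$ and $\dim V_\mu<\infty$. It is integrable if moreover all $x^\pm_{i,r}$ are locally nilpotent.
\end{defn}

Adding a fixed multiple of $\delta$ to all weights gives another module, which we call a \emph{shift} of $V$. Through the $x^\pm_{i,0}$ and $k_y$, an integrable module is an integrable module for the quantum affine algebra. So its set of weights is invariant under the affine Weyl group, and for a real root $\beta$,
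\begin{equation}\label{sat}
V_\mu\neq0\ \mbox{ and }\ (\mu,\beta)>0\ \Longrightarrow\ V_{\mu-\beta}\neq0 .
\end{equation}

For $a\in\CC^*$ let $Y_{i,a}$ be the $I$-tuple of rational functions with $i$-th entry $(qz-a)/(z-qa)$ and all other entries $1$. Put
$$
A_{i,b}=Y_{i,bq^{-1}}Y_{i,bq}\prod_{j\sim i}Y_{j,b}^{-1}.
$$
Its $j$-th entry is $g_{ji}(z,b)=(q^{c_{ji}}z-b)/(z-q^{c_{ji}}b)$. The $A_{i,b}$ are multiplicatively independent, as one sees from the highest power of $q$ that occurs. A monomial $m$ in the $Y_{i,a}$ is \emph{dominant} if its exponents are non-negative. The irreducible highest weight module $L(m)$ on whose highest weight vector the $\psi_i^\pm(z)$ act by $m$ is then integrable. Up to shift, these are all the irreducible integrable highest weight modules \cite[Proposition 1.2.16]{N1}, \cite{H1}.

\subsection{The McKay group}\label{mckay}
Let $\Gamma\subset SL_2(\CC)$ be the finite group whose irreducible modules $\rho_i$ $(i\in I)$ satisfy $\CC^2\otimes\rho_i=\bigoplus_{j\sim i}\rho_j$. Then $\dim\rho_i=n_i$. The class of a $\Gamma$-module is a vector in $\NN^I$, and tensoring with $\CC^2$ is the operator $(\tau u)_i=\sum_{j\sim i}u_j$. Let $S$ be the ring of polynomial functions on $\CC^2$. Graded $S$-modules and sheaves on $\PP^1$ are always $\Gamma$-equivariant.

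If $F$ is a coherent torsion sheaf on $\PP^1$, the classes $u_k$ of $H^0(F(k))$ have constant dimension. By the Koszul sequence they satisfy
\begin{equation}\label{rec}
u_{k-1}+u_{k+1}=\tau u_k\qquad(k\in\ZZ).
\end{equation}
For $p\in\PP^1$ let $F_p$ be the structure sheaf of the orbit of $p$. Let $E^p=\bigoplus_{k\in\ZZ}H^0(F_p(k))$, and let $u^p_k$ be the class of $E^p_k$. The stabilizer $\Gamma_p$ is cyclic, say of order $e_p$, and acts on the line $p$ by a faithful character $\chi$. Hence $u^p_k$ is induced from $\chi^{-k}$, and the simple torsion sheaves are the $F_p(j)$.

Call $p$ \emph{special} if $\Gamma_p\not\subseteq\{\pm1\}$. There are two special orbits in type $A$ and three in types $D$ and $E$. Two points have the same \emph{type} if they lie in the same special orbit or are both non-special. Then
\begin{equation}\label{type}
u^p_{k+j}=u^{p'}_k\ \mbox{ for all }k\iff p,p'\mbox{ have the same type and }e_p\mid j .
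\end{equation}
Indeed, the trivial module occurs in $u^p_k$ exactly when $e_p\mid k$. Also, if a non-central $g\in\Gamma$ has eigenvalue $\zeta$ on a line, then $\zeta^{-k}$ occurs in the trace of $g$ on $E^p_k$, as a function of $k$, exactly when that line is in the orbit of $p$.

\section{Co-finite ideals and truncated modules}\label{s2}

\subsection{}
For a Laurent polynomial $f=\sum f_rt^r$ put $x_i^\pm[f]=\sum f_rx^\pm_{i,r}$.

\begin{lem}\label{cofinite}
Let $V$ be a weight module and $\mu\in P$. For each $i$ and each sign, the $f$ with $x_i^\pm[f]V_\mu=0$ form a co-finite ideal of $\CC[t^{\pm1}]$. On $V_\mu$ the series $\psi_i^+(z)$ and $\psi_i^-(z)$ are the expansions at $\infty$ and $0$ of one rational function $\psi_i(z)$.
\end{lem}
\begin{proof}
The set in question is the kernel of a linear map to the finite dimensional space $\Hom(V_\mu,V_{\mu\pm\alpha_i})$. It is an ideal because $h_{i,1}$ and $h_{i,-1}$ preserve the weight spaces and
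$$[h_{i,\epsilon},x_i^\pm[f]]=\pm(q+q^{-1})x_i^\pm[t^{\epsilon}f]\qquad(\epsilon=\pm1).$$
Take a polynomial $f\neq0$ such that $x_i^+[f]$ kills $V_\mu$ and $V_{\mu-\alpha_i}$. The commutator relation gives $f(z)\psi_i^+(z)=f(z)\psi_i^-(z)$ on $V_\mu$, so both sides are polynomials.
\end{proof}

We call the elements of $I\times\CC^*$ \emph{points}. By the Chinese remainder theorem,
$$x_i^\pm[f]=\sum_{b\in\CC^*}X^\pm_{i,b}[f].$$
On each weight space this sum is finite, and $X^\pm_{i,b}[f]$ depends only on a finite jet of $f$ at $b$. So $X^\pm_{i,b}[f]$ makes sense for any germ $f$ at $b$. The relations involving $\psi$ become
\begin{align}
\psi_j(z)X^\pm_{i,b}[f]&=X^\pm_{i,b}[g_{ji}(z,\cdot)^{\pm1}f]\,\psi_j(z)\qquad\mbox{for generic }z,\label{r1}\\
[X^+_{i,b}[f],X^-_{j,c}[f']]&=\frac{\delta_{ij}\delta_{bc}}{q-q^{-1}}\Res_{z=b}f(z)f'(z)\psi_i(z)\frac{dz}{z}.\label{r2}
\end{align}

\begin{defn}
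Let $B$ be a set of points. A \emph{$B$-module} is a $P$-graded space with finite dimensional components, equipped with the following data:
\begin{enumerate}
\item[(a)] commuting rational operator functions $\psi_i(z)$ on each component of weight $\mu$, with $\psi_i(\infty)=\psi_i(0)^{-1}=q^{\mu_i}$;
\item[(b)] operators $X^\pm_{i,b}[f]$ of weight $\pm\alpha_i$ for $(i,b)\in B$, with the above finiteness properties.
\end{enumerate}
We require \eqref{r1} and \eqref{r2}. We also require the quadratic and Serre relations for the currents defined by $x_i^\pm[f]=\sum_bX^\pm_{i,b}[f]$.
\end{defn}

A $B$-module is a $\UU$-module if $(i,b)\in B$ for every pole $b$ of $\psi_i(z)$. We use two operations on $B$-modules.

\emph{Restriction.} For $B'\subseteq B$, forgetting the operators outside $B'$ gives a $B'$-module.

\emph{Twisting.} Let $(r_i)_{i\in I}$ be a monomial in the $Y_{j,c}^{\pm1}$ such that $r_i$ is regular at $b$ for all $(i,b)\in B$. Replace $X^-_{i,b}[f]$ by $X^-_{i,b}[r_if]$ and $\psi_i$ by $r_i\psi_i$, and translate the weights accordingly. This gives a $B$-module.

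In both cases \eqref{r1} and \eqref{r2} are clear. Each quadratic or Serre relation is only multiplied by a function that is symmetric in the variables belonging to the same vertex.

\subsection{}
The joint eigenvalues $m$ of the $\psi_i(z)$ are the \emph{$\ell$-weights}, and $V_m$ denotes the generalized eigenspace. By \eqref{r1}, $X^\pm_{i,b}[f]$ maps $V_m$ to $V_{mA_{i,b}^{\pm1}}$. In an irreducible module any two $\ell$-weights are joined by a chain of such steps. By independence of the $A_{i,b}$, each $V_m$ then lies in a single weight space. A \emph{highest weight vector} is a weight vector which is an eigenvector of all $\psi_i(z)$ and is killed by all $X^+$.

\begin{lem}\label{restr}
Let $M$ be an irreducible $B$-module.
\begin{enumerate}
\item If $M$ has a highest weight vector, then $M$ is determined by the weight and the $\ell$-weight of that vector.
\item Let $B'\subseteq B$. Let $M'\neq0$ be the sum of the $M_m$ with $m$ in one coset of the group generated by the $A_\beta$, $\beta\in B'$. If $X^-_\beta$ kills $M'$ for all $\beta\in B\setminus B'$, then $M'$ is an irreducible $B'$-module.
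\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{r1} and \eqref{r2}, the submodule generated by a vector $v$ is spanned by vectors $X^+\cdots X^+X^-\cdots X^-v'$, where $v'$ is obtained from $v$ by applying the $\psi_i(z)$. The same holds with the signs exchanged.

(1) Given two such modules, consider the submodule of their direct sum generated by the pair of highest weight vectors. Its top weight space is one dimensional, so it projects isomorphically onto both.

(2) Take $0\neq v\in M_m\subseteq M'$. In a non-zero vector of the displayed form, all the $X^-$ belong to points of $B'$. If the vector lies in $M'$, so do all the $X^+$, by independence of the $A_\beta$. Hence $v$ generates $M'$ as a $B'$-module.
\end{proof}

\subsection{Strings}
A \emph{string} at the vertex $i$ is a set $\{(i,c),(i,cq^2),\dots,(i,cq^{2r-2})\}$. Its highest \emph{state} is the product of the corresponding $Y$'s. Its other states arise by \emph{lowering} the elements one at a time, starting from $(i,cq^{2r-2})$ and going down. Lowering $(i,b)$ replaces $Y_{i,b}$ by $Y_{i,bq^2}^{-1}$. \emph{Raising} is the inverse step.

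\begin{lem}\label{strings}
Let $m$ be an $\ell$-weight of an integrable module $V$, and let $i\in I$. Then the $i$-th entry of $m$ is a product of states of finitely many strings at $i$, with the following property. Change the states arbitrarily, multiplying $m$ by $A_{i,bq}^{-1}$ or $A_{i,bq}$ whenever $(i,b)$ is lowered or raised. Then the result is again an $\ell$-weight of $V$.
\end{lem}
\begin{proof}
Fix a weight $\mu$ with $V_m\cap V_\mu\neq0$. The space $\bigoplus_kV_{\mu+k\alpha_i}$ is finite dimensional, being an integrable $U_q(\mathfrak{sl}_2)$-module with finite dimensional weight spaces. Consider its part with $\ell$-weights in the coset of $m$ modulo the $A_{i,b}$, $b\in\CC^*$. This is a module for the quantum loop algebra of $\mathfrak{sl}_2$ at $i$, and its $\ell$-weights are determined by their $i$-th entries. Choose a composition factor in which $m$ occurs. It is a tensor product of evaluation modules \cite{CP2}, and the $\ell$-weights of an evaluation module are the states of a string \cite{FR}.
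\end{proof}

\section{Integrable modules of non-zero level}\label{s3}

Let $V$ be an irreducible integrable module. Its weights lie in one coset of the root lattice, so they have a common level. Let $V[s]$ be the sum of the weight spaces of degree $s$.

\begin{lem}\label{degree}
Each $V[s]$ is finite dimensional.
\end{lem}
\begin{proof}
It is a direct sum of finite dimensional irreducible modules for the quantum group with vertices $I\setminus\{0\}$. Every summand contains the minimal dominant weight of the relevant coset of the finite root lattice. That weight space is finite dimensional, so there are finitely many summands.
\end{proof}

\begin{prop}\label{nonzero}
If the level $\kappa$ of $V$ is positive, then $V$ is a highest weight module. If it is negative, then the pull-back of $V$ by $\omega$ is a highest weight module.
\end{prop}
\begin{proof}
We may assume $\kappa>0$. For a weight $\mu$ choose a real root $\beta$ with $0<(\mu,\beta)\leq\kappa$. Then $(\mu-\beta,\delta-\beta)>0$, so $\mu-\delta$ is a weight by two applications of \eqref{sat}.

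Suppose the degrees are not bounded above. Every weight is conjugate to a dominant weight of at least the same degree, and there are finitely many dominant weights of level $\kappa$ modulo $\delta$. So there is a $\nu$ such that $\nu+k\delta$ is a weight for arbitrarily large $k$, and hence for all $k$. The Weyl orbit of $\nu$ has infinitely many classical parts, and all of them occur in $V[0]$. This contradicts Lemma \ref{degree}.

Thus there is a top degree, and in it there is a weight $\mu$ such that no $\mu+\alpha_i$ is a weight. A common eigenvector of the $\psi_i(z)$ in $V_\mu$ is a highest weight vector.
\end{proof}

\begin{lem}\label{bound}
If $V$ has level zero, then the sum of the absolute values of the exponents of its $\ell$-weights is bounded.
\end{lem}
\begin{proof}
Let $\mu$ be a weight with non-zero classical part, and choose a real root $\alpha$ with $(\mu,\alpha)>0$. By \eqref{sat}, $\mu-\alpha-k\delta$ is a weight for every $k$. So the classical part of $\mu-\alpha$ occurs in $V[0]$. Therefore the weights have only finitely many classical parts. In Lemma \ref{strings}, the total length of the strings is $\nu_i$ for some weight $\nu$, so it is bounded.
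\end{proof}

\section{Integrable modules of level zero}\label{s4}

In this section $V$ is an irreducible integrable module of level zero, and $\MM$ is its set of $\ell$-weights. A \emph{term} of a monomial is a point at which it has a non-zero exponent.

\subsection{}
Give the points the partial order generated by $(i,b)<(j,bq)$ for $i\sim j$. A \emph{line} is a set $\{i\}\times bq^{2\ZZ}$, and we give it the label $n_i$. Two lines are adjacent if they contain points $(i,b)$ and $(j,bq)$ with $i\sim j$. Each connected component of the graph of lines is a bipartite affine Dynkin diagram. It is $I$ itself if $I$ is bipartite, and the double cover of $I$ if $I$ is an odd cycle. The union of its lines is also called a \emph{component}.

The points of a component have the form $(i,aq^k)$ for a fixed $a$, and we call $k$ the \emph{height}. The heights on adjacent lines have opposite parity.

Let $\Omega$ be a subset of a component. Let $m[\Omega]$ be the vector, indexed by the lines $\lambda$ of the component, whose entry at $\lambda$ is the sum of the exponents of $m$ on $\lambda\cap\Omega$. We regard it as the classical part of a weight for the diagram of the component. So it has a level, and the simple reflections $s_\lambda$ act on it. We call $\Omega$ \emph{upper} if it contains every point greater than one of its points, and we define \emph{lower} sets similarly.

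\begin{lem}\label{move}
Let $m\in\MM$. If $\Omega$ is upper and $m[\Omega]_\lambda=r>0$, then $r$ lowerings on $\lambda$ give an element $\tilde m\in\MM$ which agrees with $m$ outside $\Omega$ and has $\tilde m[\Omega]=s_\lambda m[\Omega]$. If $\Omega$ is lower and $m[\Omega]_\lambda=-r<0$, the same holds with $r$ raisings.
\end{lem}
\begin{proof}
Let $\Omega$ be upper, and apply Lemma \ref{strings}. The states of the strings contain at least $r$ factors $Y_{i,b}$ with $(i,b)\in\lambda\cap\Omega$. In each string such factors are the next ones to be lowered, so we can lower $r$ of them. Lowering $(i,b)$ changes the exponents only at $(i,b)$, $(i,bq^2)$ and $(j,bq)$ for $j\sim i$. These points lie in $\Omega$, and $m[\Omega]$ decreases by the simple root of $\lambda$. For a lower set use the factors $Y_{i,b}^{-1}$, which are raised from the bottom up.
\end{proof}

\begin{lem}\label{level}
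Let $m\in\MM$.
\begin{enumerate}
\item The level of $m[\Omega]$ is $\leq0$ if $\Omega$ is upper, and $\geq 0$ if $\Omega$ is lower. In particular it is zero for a whole component.
\item Maximal terms of $m$ have negative exponents, and minimal terms have positive exponents.
\item If $\Omega_+$ is upper, $\Omega_-$ is lower and they are disjoint, then $m[\Omega_+]$ and $m[\Omega_-]$ are not both non-zero of level zero.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Omega$ be upper, and suppose $m[\Omega]$ is non-zero of level $\geq0$. Then it has a positive entry, and the same is true of its reflections. So Lemma \ref{move} can be applied indefinitely. By Lemma \ref{bound} some vector $\nu$ recurs. The simple roots subtracted between two occurrences add up to a positive multiple of the null root of the component. Since reflections preserve the norm of a weight, $\nu$ has level zero. This proves (1) for upper sets, and the argument for lower sets is symmetric.

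For (2), apply (1) to the set of points $\geq$ a maximal term, and to the set of points $\leq$ a minimal term.

Suppose (3) fails. The moves in $\Omega_+$ and in $\Omega_-$ do not affect each other. After finitely many moves we reach an element of $\MM$ from which we can repeat a cycle of lowerings in $\Omega_+$, changing the weight by $-c\delta$, and a cycle of raisings in $\Omega_-$, changing it by $c'\delta$. Here $c,c'>0$. Run the first cycle $tc'$ times and the second $tc$ times. The resulting $\ell$-weights, for $t\in\NN$, all have the same weight. They are distinct, by independence of the $A_\beta$. This contradicts the finite dimensionality of the weight spaces.
\end{proof}

Suppose $m\in\MM$ has no term in some component. By Lemma \ref{level}(2), $mA_\beta^{\pm1}\notin\MM$ for all $\beta$ in that component. Since $V$ is irreducible, no element of $\MM$ has a term there, and all $X^\pm_\beta$ vanish there. If this happens for every component, then $V$ is a shift of the trivial module $L(1)$.

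\begin{lem}\label{window}
Suppose the terms of $m\in\MM$ in a component have heights in $[h,h']$. Then the strings of Lemma \ref{strings} that lie in this component have heights in $[h-1,h'-1]$.
\end{lem}
\begin{proof}
Let $t$ be the greatest height in the strings on a line $\lambda$, and suppose $t\geq h'$. If an element of height $t$ has been lowered, then $m$ has a term of height $t+2$, which is impossible. Otherwise raise all strings on $\lambda$ completely. This changes only exponents at heights $\leq t$, and it gives a positive exponent at height $t$. That contradicts Lemma \ref{level}(2).

Let $s$ be the least height in these strings, and suppose $s\leq h-2$. If an element of height $s$ has not been lowered, then $m$ has a term of height $s$, which is impossible. Otherwise lower all strings on $\lambda$ completely. This changes only exponents at heights $\geq s+2$, and it gives a negative exponent at height $s+2\leq h$. Again Lemma \ref{level}(2) is contradicted.
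\end{proof}

\subsection{}
For fixed $a\in\CC^*$ and $u\in\ZZ^I$ write $Y_k^u=\prod_iY_{i,aq^k}^{u_i}$, and define $A_k^u$ in the same way. For a solution $u=(u_k)$ of \eqref{rec} put
\begin{equation}\label{slice}
m_h(u)=Y_h^{u_h}\,Y_{h+1}^{-u_{h-1}},\qquad\mbox{so that}\quad m_{h+1}(u)=m_h(u)A_{h+1}^{-u_h}.
\end{equation}

\begin{prop}\label{slices}
Suppose $V$ is not a shift of the trivial module. Then all terms of elements of $\MM$ lie in one component. Moreover there are $a\in\CC^*$ and a non-zero solution $u$ of \eqref{rec}, with $u_k\in\NN^I$, such that $m_h(u)\in\MM$ for all $h\in\ZZ$.
\end{prop}
\begin{proof}
Fix a component in which there are terms, and ignore the other components for the moment. The \emph{width} of $m\in\MM$ is the difference between the greatest and least heights of its terms. Its \emph{mass} is minus the sum of its exponents at the greatest height, weighted by the labels $n_i$. Choose $m$ of least width $T$, and of least mass among those. By Lemma \ref{level}(2), $T\geq1$. Choose $a$ so that the heights of the terms of $m$ run from $0$ to $T$. A line is called even or odd according to the parity of its heights.

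{\bf Claim:} $T=1$.

Let $T'$ be the even number in $\{T,T+1\}$. If the terms of an $\ell$-weight have heights in $[0,T']$, then by Lemma \ref{window} its strings on even lines have heights in $[0,T'-2]$. So any change of their states keeps the terms within $[0,T']$. A change on one even line does not alter the exponents on the other even lines.

Starting from $m$, take the even lines one after another, and on each of them lower all strings completely. The result $m'$ has its terms in $[1,T']$. By the choice of $m$, we get $T'=T+1$, the width of $m'$ is $T$, and its mass is at least that of $m$. Let $-b_\lambda$ be the exponent of $m'$ at height $T+1$ on the even line $\lambda$. Since $m$ has no term of that height, we have lowered exactly $b_\lambda$ elements of height $T-1$ on $\lambda$.

Starting from $m'$, take the even lines one after another again, and on each of them raise all strings completely. The result $m''$ has its terms in $[0,T]$, and its exponents on even lines are non-negative. On $\lambda$ we have raised exactly $b_\lambda$ elements of height $T-1$. So $m''$ has exponent at least $b_\lambda$ there, and it agrees with $m$ at height $T$.

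Let $\Omega_+$ be the set of points of height $\geq T-1$, and let $\Omega_-$ be its complement in the component. The vector $m''[\Omega_+]$ has a negative entry on some odd line. Its level is at least the mass of $m'$ minus the mass of $m$, which is non-negative. By Lemma \ref{level}(1), both $m''[\Omega_+]$ and $m''[\Omega_-]$ have level zero. By minimality of $T$, the monomial $m''$ has a term of height $0$. If $T\geq3$, this gives a positive entry of $m''[\Omega_-]$, contradicting Lemma \ref{level}(3). The claim follows.

Thus the part of $m$ in our component is $Y_0^{u_0}Y_1^{-u_{-1}}$, with $u_0,u_{-1}\in\NN^I$ non-zero. Extend $u$ by \eqref{rec}. The strings used in passing to $m'$ consist of single points of height $0$, so $m'=mA_1^{-u_0}$. By \eqref{slice} and Lemma \ref{level}(2), $u_1\in\NN^I$. In the same way Lemma \ref{window} shows that the strings on odd lines are single points of height $-1$. Raising them all gives $mA_0^{u_{-1}}\in\MM$, and $u_{-2}\in\NN^I$. Repeating these steps, we obtain every $m_h(u)$.

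Finally, suppose there are terms in a second component. Moves in different components are independent, so some element of $\MM$ has width one in both. Taking the two components as $\Omega_+$ and $\Omega_-$ contradicts Lemma \ref{level}(3).
\end{proof}

\section{Truncated highest weight modules}\label{s5}

Fix $a\in\CC^*$, an integer $h$, and a solution $u$ of \eqref{rec} with $u_k\in\NN^I$. Let $B_h$ be the set of points $(i,aq^k)$ with $k>h$. Let $W_k$ be a $\Gamma$-module of class $u_k$. We grade $S\otimes W_h$ by placing $W_h$ in degree $h$. For a finitely supported sequence $N=(N_k)_{k\geq h}$ in $\NN^I$, put $A^{-N}=\prod_kA_{k+1}^{-N_k}$.

\subsection{}
Let $\mathfrak M(N)$ be the set of graded quotients $Q$ of $S\otimes W_h$ of \emph{class} $N$, which means that $Q_k$ has class $N_k$ for all $k$. The preprojective algebra of $I$ is Morita equivalent to $S\rtimes\Gamma$ \cite{CBH}. After dualizing, this identifies $\mathfrak M(N)$ with Nakajima's graded quiver variety for a framing concentrated in one degree. The spaces $\Hom_\Gamma(\rho_i,Q_k)$ form vector bundles $\QQ_{i,k}$ on it. Let $\mathcal V_i$ be the sum of the duals of the $\QQ_{i,k}$, where the $k$-th summand has equivariant weight $aq^{k+1}$. Thus the $K$-theoretic Chern roots of $\mathcal V_i$ act on cohomology as $aq^{k+1}e^{-\xi}$, where $\xi$ runs over the Chern roots of the $\QQ_{i,k}$.

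We use the following results from \cite[sections 4, 9, 13 and Theorem 14.1.2]{N1}. The genericity assumption of that theorem is that the origin is the only torus fixed point of the affine quiver variety. It holds here because the framing has a single eigenvalue and $q$ is not a root of unity.

\begin{thm}[Nakajima]\label{nak}
\begin{enumerate}
\item Each $\mathfrak M(N)$ is smooth and projective, possibly empty.
\item $L(Y_h^{u_h})=\bigoplus_NH^*(\mathfrak M(N),\CC)$, and the summand indexed by $N$ is the $\ell$-weight space of $Y_h^{u_h}A^{-N}$.
\item The operator $x^-_{i,r}$ is convolution with a class $\mathcal K_i\mathcal L^r$ on a Hecke correspondence, where $\mathcal K_i$ does not depend on $r$. On this correspondence, $\mathcal V_i$ of the target minus $\mathcal V_i$ of the source is the line bundle $\mathcal L$. The two pull-backs of $\mathcal V_j$ agree for $j\neq i$.
\end{enumerate}
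\end{thm}

\subsection{}
For $\varphi\in\Hom_\Gamma(W_{h-1},S_1\otimes W_h)$, let $E_\varphi$ be the quotient of $S\otimes W_h$ by the submodule generated by the image of $\varphi$.

\begin{prop}\label{euler}
There is an irreducible $B_h$-module $L_h(u)$ with a highest weight vector of $\ell$-weight $m_h(u)$. On it, all poles of the $\psi_i(z)$ lie in $aq^\ZZ$. Its $\ell$-weights are the $m_h(u)A^{-N}$ such that, for every $\varphi$, the module $E_\varphi$ has a graded quotient of class $N$.
\end{prop}
\begin{proof}
Let $L=L(Y_h^{u_h})$, with highest weight vector $v$. By Theorem \ref{nak}(2), the operators $X^\pm_\beta$ on $L$ vanish for $\beta\notin B_h$. By \eqref{r2}, the poles of the $\psi_i(z)$ on $L$ lie in $aq^\ZZ$.

Put $(r_i)=Y_{h+1}^{-u_{h-1}}$. The function $r_i$ has a zero of order $(u_{h-1})_i$ at $aq^{h+2}$, a pole of the same order at $aq^h$, and no other zeros or poles. So we can twist the $B_h$-module $L$ by $(r_i)$. Let $L_h(u)$ be the submodule of the twist generated by $v$. The operators $X^+$ are unchanged, and only multiples of $v$ are killed by all of them. Hence every non-zero submodule contains $v$, and $L_h(u)$ is irreducible.

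Let $\Theta$ be the operator on $L$ of multiplication by $\prod_i\prod_\zeta r_i(\zeta)$, where $\zeta$ runs over the $K$-theoretic Chern roots of $\mathcal V_i$. Then $\Theta v=v$. By Theorem \ref{nak}(3) and the projection formula,
$$\Theta X^-_{i,b}[f]=X^-_{i,b}[r_if]\,\Theta .$$
Therefore $L_h(u)=\Theta L$.

The class $r_i(aq^{k+1}e^{-\xi})$ is invertible for $k\geq h$, unless $k=h+1$. In that case it is an invertible class times $\xi^{(u_{h-1})_i}$. So on $H^*(\mathfrak M(N))$ the operator $\Theta$ is multiplication by an invertible class times the Euler class of the bundle
$$\mathcal E=\Hom_\Gamma(W_{h-1},Q_{h+1}).$$
Thus $m_h(u)A^{-N}$ is an $\ell$-weight exactly when this Euler class is non-zero.

Since $Q_{h+1}$ is a quotient of $S_1\otimes W_h$, every $\varphi$ gives a section of $\mathcal E$, and these sections generate $\mathcal E$. The zeros of the section $\varphi$ are the quotients of $E_\varphi$ of class $N$. If some section has no zero, the Euler class vanishes. Suppose every section has a zero. By Bertini's theorem a general section is transversal, so the Euler class is represented by a non-empty smooth subvariety of the projective variety $\mathfrak M(N)$. Such a class is non-zero.
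\end{proof}

\section{Passage from truncated to integrable modules}\label{s6}

\subsection{}
Let $V$, $a$ and $u$ be as in Proposition \ref{slices}, and write $m_h=m_h(u)$. Let $V^h$ be the sum of the $V_m$ with $m$ in the coset of $m_h$ modulo the $A_\beta$, $\beta\in B_h$. By \eqref{slice} we have $V^{h+1}\subseteq V^h$. The union of the $V^h$ is $V$, since $X^\pm_\beta=0$ for $\beta\notin I\times aq^\ZZ$.

\begin{prop}\label{unique}
Up to shift, $V^h\cong L_h(u)$ as $B_h$-modules, and $V$ is determined by $a$ and $u$.
\end{prop}
\begin{proof}
An $\ell$-weight $m$ of $V^h$ has all its terms at heights $\geq h$. If $\beta\notin B_h$, then $mA_\beta^{-1}$ has a minimal term with negative exponent. So $X^-_\beta$ kills $V^h$, and $V^h$ is irreducible by Lemma \ref{restr}(2). If $\beta\in B_h$, then $m_hA_\beta$ has a maximal term with positive exponent. So $V_{m_h}$ contains a highest weight vector of $V^h$, and Lemma \ref{restr}(1) gives the first statement.

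Let $V'$ be another module with the same $a$ and $u$, shifted so that $m_0$ has the same weight in $V$ and $V'$. The spaces $V_{m_0}$ and $V'_{m_0}$ are one dimensional, and we fix an isomorphism between them. For each $h\leq0$ it extends uniquely to an isomorphism $V^h\to V'^h$ of $B_h$-modules. These maps preserve $\ell$-weights, so by uniqueness they are compatible. Their union is an isomorphism of $\UU$-modules.
\end{proof}

\begin{prop}\label{simple}
There are $p\in\PP^1$ and $j\in\ZZ$ such that $u_k=u^p_{k+j}$ for all $k$.
\end{prop}
\begin{proof}
Take $h=0$ in section \ref{s5}. For each $N$, the set of $\varphi$ such that $E_\varphi$ has a quotient of class $N$ is closed, because $\mathfrak M(N)$ is projective. There are countably many $N$. So we can choose $\varphi$ outside all those closed sets that are proper. Put $E=E_\varphi$. By Propositions \ref{euler} and \ref{unique}, the $\ell$-weights of $V^0$ are exactly the $m_0A^{-N}$, where $N$ is the class of a finite dimensional graded quotient of $E$.

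{\bf Claim:} $E_k$ has class $u_k$ for all $k\geq0$.

Since $m_{k+1}$ is an $\ell$-weight of $V^0$, the class $[E_k]$ is at least $u_k$. Assume the claim in degrees less than $k$. The quotient $E/E_{>k}$ then gives the $\ell$-weight $m_kA_{k+1}^{-[E_k]}$. It has no terms below height $k$, and its exponents at height $k$ are $u_k-[E_k]$. These are non-negative by Lemma \ref{level}(2), which proves the claim.

Every $m_k$ has level zero, so $\dim E_k$ is a positive constant. Hence $E$ defines a non-zero torsion sheaf $F$ on $\PP^1$, and $E_k=H^0(F(k))$ for large $k$. By \eqref{rec}, $u_k$ is the class of $H^0(F(k))$ for all $k$.

Suppose $F$ has a non-zero proper subsheaf $F'$. Let $u'$ and $u''$ be the sequences attached to $F'$ and $F/F'$, so that $u=u'+u''$. For large $s$, consider the submodule of $E$ which is zero in degrees less than $s$, equals $H^0(F'(k))$ for $k=s,s+1$, and equals $E_k$ for $k\geq s+2$. By \eqref{slice}, its quotient gives the $\ell$-weight
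$$m=m_s(u')\,m_{s+2}(u'').$$
In the component that contains the terms, let $\Omega_+$ consist of the points of height $\geq s+2$, and let $\Omega_-$ consist of the others. Both $m[\Omega_+]$ and $m[\Omega_-]$ are non-zero of level zero, contradicting Lemma \ref{level}(3). So $F$ is simple, that is, $F\cong F_p(j)$.
\end{proof}

\subsection{}
It remains to show that all these sequences occur.

\begin{prop}\label{exist}
For every $p\in\PP^1$ and $a\in\CC^*$ there is an irreducible integrable module $L(p,a)$ of level zero having all the $m_h(u^p)$ as $\ell$-weights.
\end{prop}
\begin{proof}
Write $u=u^p$ and $L_h=L_h(u)$. Normalize the weights compatibly with \eqref{slice}.

The $\ell$-weights $m_h(u)A^{-N}$ of $L_h$ satisfy $0\leq N_h\leq u_h$. Let $L_h'$ be the part of $L_h$ with $N_h=u_h$. It is killed by $X^-_\beta$ for all $\beta$ of height $h+1$. Every $E_\varphi$ has the quotient $W_h$, so $m_{h+1}(u)$ occurs in $L'_h$, and it is the $\ell$-weight of a highest weight vector. By Lemma \ref{restr}, $L_h'\cong L_{h+1}$ as $B_{h+1}$-modules. We get embeddings $L_{h+1}\subseteq L_h$, and each $\ell$-weight space of $L_{h+1}$ is a full $\ell$-weight space of $L_h$. Let $L(p,a)$ be the union of the $L_h$ as $h\to-\infty$.

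{\bf Claim:} $L(p,a)$ has finitely many $\ell$-weights of each weight, and their exponents are bounded.

Let $x,y$ be a basis of $S_1$, and take $W_k=E^p_k$. The map $\varphi(e)=x\otimes ye-y\otimes xe$ is $\Gamma$-equivariant, and it is unchanged by a unimodular change of basis. We may assume that $x$ does not vanish on the orbit of $p$. Then multiplication by $x$ is bijective on $E^p$, and the relations $\varphi$ express the action of $y$ through that of $x$. Hence $E_\varphi=E^p_{\geq h}$. By Proposition \ref{euler}, every $\ell$-weight of $L_h$ comes from a graded submodule $E'\subseteq E^p_{\geq h}$ of finite codimension.

Let $d$ be the size of the orbit, and let $s$ be the least degree with $E'_s\neq0$. A non-zero element of $E'_s$ is non-zero at some point of the orbit. Multiply it by a form of degree $d-1$ which vanishes exactly at the other points, and then apply $\Gamma$. This shows that $E'_k=E^p_k$ for $k\geq s+d-1$. So the $\ell$-weight is
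$$m_s(u)\prod_{k=s}^{s+d-2}A_{k+1}^{-N_k}\qquad\mbox{with }0\leq N_k\leq u_k .$$
The sequence $u$ is periodic, so the exponents are bounded. By \eqref{slice} and since each $u_k$ is non-zero, a given weight allows only finitely many $s$. This proves the claim.

Thus the weight spaces of $L(p,a)$ are finite dimensional, and on each of them only finitely many $X^\pm_\beta$ are non-zero. Any relation, applied to a given vector, can therefore be checked inside some $L_h$. So $L(p,a)$ is an $(I\times aq^\ZZ)$-module. All poles of the $\psi_i(z)$ lie in $aq^\ZZ$, so it is a $\UU$-module. It is irreducible because all the $L_h$ are. It is integrable because the classical parts of its weights are bounded. Its level is $\dim E^p_0-\dim E^p_{-1}=0$.
\end{proof}

\begin{thm}\label{main}
Up to isomorphism and shift, the irreducible integrable $\UU$-modules with finite dimensional weight spaces are the following:
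\begin{enumerate}
\item the highest weight modules $L(m)$, where $m$ is a dominant monomial;
\item the pull-backs of the $L(m)$ by $\omega$, where $m\neq1$ is dominant;
\item the level zero modules $L(p,a)$, where $p\in\PP^1$ and $a\in\CC^*$.
\end{enumerate}
The only coincidences are in the third class: $L(p,a)$ is isomorphic to a shift of $L(p',a')$ if and only if $p$ and $p'$ have the same type and $a'/a\in q^{e_p\ZZ}$. In particular, the non-trivial modules of level zero form three one-parameter families in type $A$, and four in types $D$ and $E$.
\end{thm}
\begin{proof}
Proposition \ref{nonzero} covers non-zero level. Let $V$ be of level zero and not a shift of $L(1)$. By Propositions \ref{slices} and \ref{simple}, after multiplying $a$ by a power of $q$ we may assume $u=u^p$. Propositions \ref{unique} and \ref{exist} then show that $V$ is a shift of $L(p,a)$.

The three classes are distinguished by the level and, at level zero, by the dimension. In the first two classes $m$ is determined by the module.

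Suppose $L(p,a)$ is isomorphic to a shift of $L(p',a')$. Then $a'=aq^j$ for some $j$. A non-trivial product of the $A_{i,aq^k}^{\pm1}$ has terms whose heights differ by at least two. So for each $h$ the module has only one $\ell$-weight with all terms at heights $h$ and $h+1$. This gives $u^{p'}_k=u^p_{k+j}$ for all $k$. By \eqref{type}, the points have the same type and $e_p\mid j$. The converse follows from \eqref{type} and Proposition \ref{unique}.
\end{proof}

{\bf Remark:} The module $L(p,a)$ is recognised by a single $\ell$-weight $m_0(u^p)$. In type $A$ the two special orbits give $Y_{0,a}Y_{j,aq}^{-1}$, where $j$ is one of the two neighbours of $0$. These are the vector representations. For non-special $p$ one gets
$$\prod_{i\ \mathrm{even}}Y_{i,a}^{n_i}\prod_{i\ \mathrm{odd}}Y_{i,aq}^{-n_i}$$
if the diagram is bipartite with $0$ even, and $\prod_iY_{i,a}Y_{i,aq}^{-1}$ if it is an odd cycle.

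\smallskip
{\bf Remark:} We have not treated $A_1^{(1)}$, the non simply laced types, or the second deformation parameter available in type $A$. Nor have we treated the larger algebra which has a second central element and a second degree operator.

\end{document}
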